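# Simple torsion groups in the Monod–Shalom class, and continuity of the Gromov norm under Dehn filling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finitely generated infinite simple torsion groups $Q$ with $H^2_b(Q,\ell^2Q)\neq0$. Thus a group in the Monod–Shalom class $\mathcal C_{\rm reg}$ need not be acylindrically hyperbolic, and need not contain an element of infinite order. We also prove that the simplicial volumes of long Dehn fillings of a cusped hyperbolic manifold converge to that of the manifold, in every dimension. Both results come from one theorem: bounded cocycles can be carried across a long Dehn filling with arbitrarily small loss in norm.

## 1. Introduction

### The class $\mathcal C_{\rm reg}$

A countable group $G$ belongs to $\mathcal C_{\rm reg}$ if $H^2_b(G,\ell^2G)\ne0$. Monod and Shalom introduced this class as a cohomological form of negative curvature and built their orbit equivalence rigidity theory on it [MS2]. It contains the non-elementary hyperbolic groups [MMS]. The most general membership theorem so far is that it contains all countable acylindrically hyperbolic groups [Ha, HO, BBF].

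Monod asked for a geometric characterisation of the class [Mo, Problem J]. The natural candidate is recorded in [Be, Question 8.2]:

> Is every group in $\mathcal C_{\rm reg}$ acylindrically hyperbolic?

The nearest known examples are the torsion groups with positive first $\ell^2$-Betti number of Osin and Lück–Osin; see the discussion in [MO]. They lie in Thom's related class $\mathcal D_{\rm reg}$, which is not known to be contained in $\mathcal C_{\rm reg}$. A passing remark in [BKKO] calls the inclusion of acylindrically hyperbolic groups in $\mathcal C_{\rm reg}$ proper, but I know of no published example.

We answer the question negatively. Below, $\|\cdot\|$ denotes Gromov's seminorm on real homology.

**Theorem A.** *Let $G$ be a non-elementary hyperbolic group with no non-trivial finite normal subgroup, and let $\varepsilon>0$. There is an infinite simple torsion quotient $\pi\colon G\to Q$ such that*

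1. *$H^2_b(Q,\ell^2Q)\neq0$;*
2. *$\|\pi_*\alpha\|\ge(1-\varepsilon)\|\alpha\|$ for all $k\geq2$ and all $\alpha\in H_k(G;\mathbb R)$.*

Taking for $G$ a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$, we see that $\mathcal C_{\rm reg}$ contains a finitely generated simple torsion group with property (T). Such a group has no non-trivial free subgroup, and no loxodromic element in any action on a hyperbolic space. Taking for $G$ the fundamental group of a closed oriented hyperbolic $k$-manifold gives a finitely generated simple torsion group with $H^k_b(Q;\mathbb R)\ne0$, for any prescribed $k\ge2$.

### Dehn filling

Throughout, a *relatively hyperbolic group* is a finitely generated group $G$ that is hyperbolic relative to finitely generated proper subgroups $P_1,\dots,P_m$. A *filling* is a quotient $\pi\colon G\to\bar G=G/N$, where $N$ is the normal closure of subgroups $N_i\lhd P_i$. A statement holds for *all sufficiently long fillings* if it holds whenever the $N_i$ avoid some fixed finite subset of $G\smallsetminus\{1\}$.

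**Theorem B.** *Suppose the $P_i$ are amenable. Let $k\ge 2$, $\alpha\in H_k(G;\mathbb R)$ and $\varepsilon>0$. For all sufficiently long fillings,*
$$(1-\varepsilon)\|\alpha\|\le\|\pi_*\alpha\|\le\|\alpha\|.$$

Now let $M$ be a compact oriented $n$-manifold, $n\geq 3$, obtained by truncating the cusps of a finite-volume hyperbolic manifold $M^\circ$ with toral cusps. Choose a totally geodesic subtorus $T_i$ in each boundary torus. Collapsing each parallel copy of each $T_i$ to a point gives a closed pseudomanifold $M_T$. It is a manifold when the $T_i$ are circles. It is called a *$2\pi$-filling* if every $T_i$ has injectivity radius greater than $\pi$.

Fujiwara and Manning [FM2] proved that the simplicial volume of a $2\pi$-filling satisfies
$$0<\|M_T\|\le\|M,\partial M\|=\operatorname{Vol}(M^\circ)/v_n ,$$
where $v_n$ is the volume of the regular ideal $n$-simplex. See [B+, PS] for generalisations. They conjectured that the numbers $\|M_T\|$ approach the upper bound without attaining it [FM2, Conjecture 1.8, Question 1.9]. In dimension three this goes back to Thurston [Th]. They also asked whether $\|M_T\|$ depends continuously on the marked group $\pi_1M_T$ [FM2, Question 1.10].

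**Theorem C.**

1. *$\|M_T\|\to\operatorname{Vol}(M^\circ)/v_n$ as the least injectivity radius of the $T_i$ tends to infinity.*
2. *Simplicial volume is continuous on the set of fundamental groups of $2\pi$-fillings of $M$, marked by a fixed finite generating set of $\pi_1M$.*

This proves the convergence part of the conjecture and answers the continuity question. We do not prove the conjectured strict inequality. We also do not decide whether every *finitely presented* group in $\mathcal C_{\rm reg}$ is acylindrically hyperbolic.

### Method

The starting point is the cocycle of Duchesne and Monod on a dendrite [DM], which extends the tree cocycle of [MS1]. Each point of the dendrite contributes a term that depends only on how three given points are distributed among its complementary components. At most one term is non-zero. So the bound on the cocycle comes from separation alone, and no metric constant enters it.

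A torsion group cannot act non-elementarily on a dendrite [DM], so we use this mechanism on one finite set at a time. In a hyperbolic space with widely separated cone points, we define "complementary components" at each cone point by a threshold on Gromov products. On any given finite set, most thresholds give exactly the separation pattern of a dendrite. Cutting a simplex at all separating points then leaves at most one simplex. Averaging over thresholds gives a chain map of norm $1+\varepsilon$. Since $\varepsilon$ is arbitrary, the construction survives infinitely many successive fillings.

Several other ideas are borrowed. Perturbing projections so that they become exactly local comes from [BBFS]. Lemma 2.3(b) has counterparts in [HO, BBFS]. Cutting simplices along a Bass–Serre tree is used in [B+]. Torsion quotients by iterated filling go back to Gromov and Olshanskii [Ol].

**Conventions.** For a set $S$, let $C_k(S)$ be the space of real oriented chains of the full simplex on $S$, with the $\ell^1$-norm. Thus $[x_0,\dots,x_k]$ is alternating in its entries. If $G$ acts on $S$ and $V$ is a normed $G$-module, a *$k$-cocycle on $S$* is a bounded, alternating, equivariant map $c\colon S^{k+1}\to V$ with $dc=0$. It carries the supremum norm. For $S=G$, alternating chains and cochains compute homology and bounded cohomology with their usual seminorms. See [Fr] for this and the other standard facts on bounded cohomology used below.

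## 2. Cutting simplices

Let $Y$ be a metric space with Gromov products $(x|y)_v=\frac12\big(d(x,v)+d(y,v)-d(x,y)\big)$. Assume that $\delta\ge1$ and
$$(x|z)_v\ge\min\{(x|y)_v,(y|z)_v\}-\delta\qquad\text{for all }x,y,z,v.$$
We often use the identity $(x|y)_v+(x|v)_y=d(v,y)$.

Let a group $\Gamma$ act isometrically on $Y$, preserving subsets $A\subset S\subset Y$. Points of $A$ are called *apexes*. Assume $R\ge100\delta$ and
$$d(v,x)\ge10R\qquad\text{for all } v\in A,\ x\in S\smallsetminus\{v\}.\tag{1}$$
A finite subset of $S$ is *$r$-clear* if $(x|y)_v\ge r$ for all its points $x,y$ and all $v\in A\smallsetminus\{x,y\}$.

**Proposition 2.1.** *For $n\ge2$ and $\varepsilon>0$ there is $\kappa(n,\varepsilon)\geq100$ with the following property. If $R\ge\kappa(n,\varepsilon)\delta$, there is a $\Gamma$-equivariant chain map $\Psi\colon C_k(S)\to C_k(S)$, $0\le k\le n$, such that*

* *its image consists of combinations of $R$-clear simplices;*
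* *it fixes every $3R$-clear simplex;*
* *it has norm at most $1+\varepsilon$ in degrees $2,\dots,n$.*

The proof occupies this section.

### Step 1. Directions at an apex

Fix $v\in A$. An apex $y\neq v$ *hides* a point $x\in S\smallsetminus\{v,y\}$ from $v$ if $(x|v)_y\le4R$. Let $\approx_v$ be the equivalence relation on $S\smallsetminus\{v\}$ generated by hiding. The notation $x\approx_vy$ includes the assertion that $x,y\ne v$.

**Lemma 2.2.** *If $x\approx_vy$, then $(x|y)_v\ge5R$.*

*Proof.* Write $|x|=d(v,x)$, and base all products at $v$. If $y$ hides $x$, then $(x|y)\ge|y|-4R$, and $|x|\ge|y|+2R$ by (1).

Let $x_0,\dots,x_m$ be distinct points such that, of any two consecutive ones, one hides the other. Let $|x_i|$ be minimal. We show by induction on $m$ that
$$(x_i|x_l)\ge|x_i|-4R-\delta\qquad\text{for all }l.\tag{2}$$
This gives $(x_0|x_m)\ge6R-2\delta\geq 5R$, as required.

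The case $l=i$ is trivial, so by symmetry assume $l<i$. By minimality $x_i$ hides $x_{i-1}$. So $x_i$ is an apex and $(x_i|x_{i-1})\ge|x_i|-4R$.

Choose $j<i$ with $|x_j|$ minimal among $|x_0|,\dots,|x_{i-1}|$. By induction, $(x_j|x_k)\ge|x_j|-4R-\delta$ for all $k<i$. Hence $(x_i|x_j)\ge|x_i|-4R-2\delta$, and so
$$10R\le d(x_i,x_j)\le|x_j|-|x_i|+8R+4\delta .$$
In particular $|x_j|\ge|x_i|+2\delta$. Therefore
$$(x_{i-1}|x_l)\ge|x_j|-4R-2\delta\ge|x_i|-4R.$$
One more use of hyperbolicity gives (2). ∎

For $x,y\in S\smallsetminus\{v\}$ put
$$\gamma_v(x,y)=\min\Big\{4R,\ \sup_{x'\approx_vx,\ y'\approx_vy}(x'|y')_v\Big\}.$$
This depends only on the $\approx_v$-classes of $x$ and $y$, and it equals $4R$ if $x\approx_vy$. Lemma 2.2 and hyperbolicity give
$$\min\{4R,(x|y)_v\}\le\gamma_v(x,y)\le(x|y)_v+2\delta,\tag{3}$$
$$\gamma_v(x,z)\ge\min\{\gamma_v(x,y),\gamma_v(y,z)\}-3\delta.\tag{4}$$
For distinct apexes $v,w$, (3) and the definition of hiding give
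$$\gamma_w(x,v)<4R\quad\Longrightarrow\quad x\approx_vw.\tag{5}$$

### Step 2. Separation

All thresholds $t$ below satisfy $t\le3R$. An apex $v\notin\{x,z\}$ *$t$-separates* $x$ and $z$ if $\gamma_v(x,z)<t$. It then also $3R$-separates them.

**Lemma 2.3.** *Let $x,z\in S$.*

*(a) If distinct apexes $v,w$ both $3R$-separate $x,z$, and $d(x,v)\le d(x,w)$, then*
$$d(x,w)\ge d(x,v)+R,\qquad x\approx_wv,\qquad z\approx_vw.$$
*The $3R$-separators of $x,z$ form a finite set, linearly ordered by distance from $x$.*

*(b) Given $y\in S$, call such a separator $v$ exceptional if neither $y\approx_vx$ nor $y\approx_vz$. At most two separators are exceptional.*

*Proof.* (a) By (3), both $(x|z)_v$ and $(x|z)_w$ are less than $3R$. So both $(v|z)_x$ and $(w|z)_x$ exceed $d(x,v)-3R$. It follows that $(v|w)_x>d(x,v)-3R-\delta$, that is,
$$(x|w)_v<3R+\delta.$$
Thus $v$ hides $x$ from $w$. By (1) we also get $d(x,w)\ge d(x,v)+4R-2\delta$ and $(x|v)_w>7R-\delta$. Since $(x|z)_w<3R$, hyperbolicity forces $(v|z)_w<3R+\delta$. So $w$ hides $z$ from $v$. Finiteness follows because every separator is within $d(x,z)+3R$ of $x$.

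(b) Suppose $u,v,w$ are exceptional, in this order. If $y=v$, then $y\approx_wx$ by (a), a contradiction. So $y\neq v$, and by (4) one of $\gamma_v(x,y)$, $\gamma_v(y,z)$ is less than $4R$.

In the second case $\gamma_v(y,w)<4R$ by (a). Then $y\approx_wv\approx_wx$ by (5) and (a), a contradiction. In the first case we get $y\approx_uv\approx_uz$ in the same way. ∎

Let $W\subset S$ be finite. Call $t$ *good for $W$* if, for every apex $v$, the relation $\gamma_v(x,y)\ge t$ is an equivalence relation on $W\smallsetminus\{v\}$. Its classes play the part of the complementary components of $v$. Goodness passes to subsets, and it is automatic if $|W|\le2$.

If $t$ is bad, then $\gamma_v(x,z)<t\le\min\{\gamma_v(x,y),\gamma_v(y,z)\}$ for some $x,y,z\in W$ and some $v$. This $v$ is exceptional in the sense of Lemma 2.3(b). By (4), the inequalities confine $t$ to an interval of length at most $3\delta$. Hence
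$$\text{the set of thresholds that are bad for $W$ has measure at most }6\delta|W|^3.\tag{6}$$

Let $\operatorname{Sep}_t(W)$ be the set of apexes that $t$-separate two points of $W$, and put $H_t(W)=W\cup\operatorname{Sep}_t(W)$. This is a finite set.

**Lemma 2.4.** *We have $\operatorname{Sep}_t(H_t(W))=\operatorname{Sep}_t(W)$. If $t$ is good for $W$, it is good for $H_t(W)$.*

*Proof.* It suffices to show that, for every apex $v$, every $w\in H_t(W)\smallsetminus\{v\}$ is $\approx_v$-equivalent to a point of $W$. Suppose $w$ $t$-separates $x,y\in W$. By (4), one of $\gamma_w(x,v)$, $\gamma_w(y,v)$ is less than $4R$. Now apply (5). ∎

### Step 3. Cutting at a good threshold

Let $L_t$ be the simplicial complex of finite sets $W\subset S$ with $\operatorname{Sep}_t(W)=\varnothing$. It grows as $t$ decreases.

Let $\sigma$ be a simplex, let $t$ be good for its vertex set, and put $H=H_t(\sigma)$. Each $v\in\operatorname{Sep}_t(\sigma)$ partitions $H\smallsetminus\{v\}$ into classes. For such a class $U$, let $r_U\colon H\to H$ fix $U$ pointwise and send everything else to $v$. Define $\Theta_v$ on $C_*(H)$ to be the identity in degree $0$, and
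$$\Theta_v=\sum_U(r_U)_*\qquad\text{in positive degrees}.$$

If $x,y$ lie in different classes, then $\Theta_v[x,y]=[x,v]+[v,y]$. All other edges are fixed. So $\Theta_v$ is a chain map.

A simplex survives under $r_U$ only if all but at most one of its vertices lie in $U$. In degree at least two, this happens for at most one $U$. This is the counting argument behind the dendrite cocycle.

The operators $\Theta_v$ commute. Indeed, let $v\ne w$, let $U$ be the class at $v$ containing $w$, and let $U'$ be the class at $w$ containing $v$. By (5), $H=U\cup U'$. So any other classes $B$ at $v$ and $B'$ at $w$ satisfy $B\cup\{v\}\subset U'$ and $B'\cup\{w\}\subset U$. It follows that
$$r_Ur_{U'}=r_{U'}r_U,\qquad r_Br_{U'}=r_{U'}r_B=r_B,\qquad r_Ur_{B'}=r_{B'}r_U=r_{B'}.$$
The maps $r_Br_{B'}$ and $r_{B'}r_B$ are constant, so they vanish on chains of positive degree.

Define
$$\Phi_t\sigma=\Big(\prod_{v\in\operatorname{Sep}_t(\sigma)}\Theta_v\Big)\sigma .$$

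**Lemma 2.5.** *Let $t$ be good for $\sigma$. Then $\partial\Phi_t\sigma=\Phi_t\partial\sigma$, and $\Phi_t\sigma$ is a chain in $L_t$ with vertices in $H_t(\sigma)$. It equals $\sigma$ if $\sigma\in L_t$. If $\dim\sigma\ge2$, it is zero or a single oriented simplex.*

*Proof.* Let $\tau$ be a face of $\sigma$. If $v\in\operatorname{Sep}_t(\tau)$, then $\Theta_v$ restricts to the corresponding operator on $C_*(H_t(\tau))$. Otherwise $H_t(\tau)\smallsetminus\{v\}$ lies in one class by Lemma 2.4, so $\Theta_v$ restricts to the identity. This proves the boundary formula.

By commutativity, $\Phi_t\sigma$ lies in the image of each $\Theta_v$. So no $v\in\operatorname{Sep}_t(\sigma)$ separates two vertices of one of its simplices. No other apex does so either, by Lemma 2.4. The remaining statements follow from the definition and the counting argument above. ∎

### Step 4. Bad thresholds

The map $\Phi_t$ is defined on edges for every $t$.

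**Lemma 2.6.** *For every $t\leq 3R$, the cycle $\Phi_t\partial[x,y,z]$ is the chain of a closed edge path of length at most $9$.*

*Proof.* Let $v_1,\dots,v_m$ be the $t$-separators of $x,z$ in order, and put $v_0=x$ and $v_{m+1}=z$. By Lemma 2.3(a), the two classes at $v_i$ consist of the earlier and the later vertices. So $\Phi_t[x,z]$ is the path $\sum_i[v_i,v_{i+1}]$. By Lemma 2.4, $\Phi_t[v_i,v_j]$ is its subpath from $v_i$ to $v_j$.

Let $p_x$ be the last vertex of the maximal common initial segment of the paths from $x$ to $y$ and from $x$ to $z$. Define $p_y$ and $p_z$ likewise. In whichever order $p_x$ and $p_z$ occur on the path from $x$ to $z$,
$$\Phi_t[x,z]=\Phi_t[x,p_x]+\Phi_t[p_x,p_z]+\Phi_t[p_z,z].$$
The outer terms cancel around the triangle. So it suffices to show that at most two vertices lie strictly between $p_x$ and $p_z$.

Suppose $y\approx_{v_i}z$. Then $v_i$ lies on the path from $x$ to $y$, so by the subpath property it does not come after $p_x$. It does not lie on the path from $y$ to $z$, so it comes before $p_z$. Thus it is not strictly between $p_x$ and $p_z$. The same holds if $y\approx_{v_i}x$. Now apply Lemma 2.3(b). ∎

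**Lemma 2.7.** *Let $s\leq 3R$, and let $\zeta$ be a cycle of positive degree in $L_s$ with at most $m$ vertices. Then $\zeta$ bounds a chain in $L_{s-10m^3\delta}$ that uses only these vertices and has norm at most $\|\zeta\|$.*

*Proof.* Splitting $\zeta$ into components, we may assume that its vertex set $W$ spans a connected subcomplex of $L_s$. By (6), some $t\in[s-10m^3\delta,\ s-3m\delta]$ is good for $W$.

For an apex $v\notin W$, connectedness and (4) give $\gamma_v(x,y)\ge s-3m\delta\ge t$ for all $x,y\in W$. Hence $H_t(W)=W$.

Cone $\zeta$ off from one of its vertices, in the full simplex on $W$, and apply $\Phi_t$. Since $\Phi_t\zeta=\zeta$, Lemma 2.5 shows that the result is the required chain. ∎

### Step 5. Proof of Proposition 2.1

For $t\in[2R,3R]$ we define a chain map $\Psi_t$ by induction on degree. It satisfies $\Psi_t\sigma=\Phi_t\sigma$ whenever $t$ is good for $\sigma$, which defines it in degrees $0$ and $1$. In degree $k\ge2$, the chain $\Psi_t\sigma$ will lie in $L_{t-a_k\delta}$, and its norm and number of vertices will be at most $M_k$. The constants are given by $a_1=0$, $m_2=9$ and
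$$a_k=a_{k-1}+10m_k^3,\qquad M_k=2^{m_k}m_k,\qquad m_{k+1}=(k+2)M_k .$$

If $t$ is good for a $k$-simplex $\sigma$, it is good for all faces of $\sigma$, so $\partial\Psi_t\sigma=\Psi_t\partial\sigma$ by Lemma 2.5.

Suppose $t$ is bad for $\sigma$. The cycle $\Psi_t\partial\sigma$ lies in $L_{t-a_{k-1}\delta}$. Its norm and number of vertices are at most $m_k$, by Lemma 2.6 or by induction. By Lemma 2.7 it has a filling in $L_{t-a_k\delta}$ on the same vertices. Let $\Psi_t\sigma$ be the unique such filling of least $\ell^2$-norm. Its $\ell^2$-norm is at most $m_k$, so its $\ell^1$-norm is at most $M_k$.

The definition involves no choices, so $\Psi_t$ is equivariant. For fixed $\sigma$, all vertices that occur lie in the finite set $H_{3R}(\sigma)$. Hence $\Psi_t\sigma$ depends on $t$ through finitely many inequalities, and is a step function of $t$. Put
$$\Psi\sigma=\frac1R\int_{2R}^{3R}\Psi_t\sigma\,dt .$$
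By (6) and Lemma 2.5, in degree $k\ge2$ we have
$$\|\Psi\sigma\|\le1+6(k+1)^3M_k\,\delta/R .$$
This is at most $1+\varepsilon$ for all $k\le n$ once $R/\delta$ is large. By (3), all simplices that occur are $R$-clear once $R\ge(a_n+2)\delta$. Again by (3), a $3R$-clear simplex has no separators, so every $\Psi_t$ fixes it. ∎

## 3. Carrying cocycles across a filling

Let $G$ be hyperbolic relative to $P_1,\dots,P_m$. Put $A=\bigsqcup_iG/P_i$ and $S=G\sqcup A$. For a filling $\bar G=G/N$, let $p\colon S\to\bar S=S/N$ be the projection.

**Theorem 3.1.** *Fix $n\ge2$, $\varepsilon>0$ and a finite set $F\subset S$. For all sufficiently long fillings, $p$ is injective on $F$ and the following holds.*

*Let $2\le k\le n$, let $V$ be a normed $\bar G$-module, and let $c$ be a $V$-valued $k$-cocycle on the $G$-set $S$. Then there is a $V$-valued $k$-cocycle $\bar c$ on the $\bar G$-set $\bar S$ with $\|\bar c\|\le(1+\varepsilon)\|c\|$ and*
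$$\bar c(px_0,\dots,px_k)=c(x_0,\dots,x_k)\qquad\text{for all }x_0,\dots,x_k\in F.$$

### The spaces

Let $X_\infty$ be the cusped graph of [GM1]. It is a Cayley graph of $G$ with a horoball attached to each coset $gP_i$. The horoball has vertices $(h,j)$, where $h\in gP_i$ and $j\ge0$ is the *depth*, and $(h,0)$ is identified with $h$. Vertical edges join $(h,j)$ to $(h,j+1)$. Horizontal edges join $(h,j)$ to $(h',j)$ when $h,h'$ are within $2^j$ in the word metric of the coset.

We use the following known facts.

* **(F1)** For all sufficiently long fillings, $N$ misses any prescribed finite subset of $G\smallsetminus\{1\}$, we have $N\cap P_i=N_i$, and $\bar G$ is hyperbolic relative to the groups $P_i/N_i$ [Os, Theorem 1.1].
* **(F2)** There is $\delta_0$ such that, for all sufficiently long fillings, the cusped graph $X_\infty/N$ of $\bar G$ is $\delta_0$-hyperbolic. See [AGM, Proposition 2.3], and [GM2, Theorem 2.19] for the statement allowing torsion. Loops and multiple edges are ignored.
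* **(F3)** In a $\delta_0$-hyperbolic cusped graph, the part of a horoball of depth at least $D$ is convex once $D$ is large in terms of $\delta_0$ [GM1, Lemma 3.26].
* **(F4)** Coning off a family of convex subgraphs of a $\delta_0$-hyperbolic graph gives a hyperbolic graph, with constant depending only on $\delta_0$ [KR, Proposition 2.6].

Let $R$ be a large integer. Form a graph $X$ from $X_\infty$ as follows. Delete all vertices of depth at least $10R$. In each horoball add an apex, joined to all vertices of depth $10R-1$, and give it depth $10R$. We identify the set of apexes with $A$.

Put $Y=X/N$, and write $p\colon X\to Y$ for the projection. This map is $1$-Lipschitz, and edge paths in $Y$ lift to $X$.

For all sufficiently long fillings, the vertex set of $Y$ is $\delta$-hyperbolic, with $\delta\ge1$ *independent of $R$ and of the filling*. To see this, cone off the part of depth at least $10R-1$ in each horoball of $X_\infty/N$. The result is uniformly hyperbolic by (F2)–(F4). Deleting the original vertices of depth at least $10R$ yields $Y$. This deletion does not change the remaining distances, since a path can use the apex instead.

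Let $e(x)$ denote depth. In both $X$ and $Y$, if $v$ is an apex and $x\ne v$ is an apex or a group element, then
$$d(v,x)\ge10R+e(x).\tag{7}$$
In particular (1) holds for $\bar S\subset Y$.

Choose $\ell$ such that each $x\in F$ equals, or contains as a coset, an element $x'\in G$ of word length at most $\ell$. Fix $R$ large, with
$$R\ge\max\{2\ell,\ \kappa(n+1,\varepsilon)\delta\}.$$

The graph $X\smallsetminus A$ is locally finite, and $G$ acts freely on its vertices with finitely many orbits. So only finitely many conjugacy classes of $G$ move some vertex by at most $40R$ in this graph. By (F1), all sufficiently long fillings therefore satisfy:

> **(I)** If a path in $X\smallsetminus A$ has length at most $40R$ and its endpoints have the same image in $Y$, then its endpoints coincide.

Fix such a filling. By (I), a path in $Y$ that avoids the apexes has a unique lift from each preimage of its starting point. If it is closed and has length at most $40R$, its lifts are closed.

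### Lifting clear simplices

We use two standard facts. A geodesic from $a$ to $b$ stays at distance at least $(a|b)_v$ from $v$. On geodesics from $a$ to $b$ and from $a$ to $c$, the points at distance $i\le(b|c)_a$ from $a$ are at most $4\delta$ apart.

**Lemma 3.2.** *Let $Z$ be a non-empty set of vertices of $Y$ such that $(a|b)_v\ge R/3$ for all $a,b\in Z$ and all apexes $v$. Then $Z$ has a distance-preserving lift to $X$, unique up to translation by $N$.*

*Proof.* Consider a geodesic triangle with corners in $Z$, possibly repeated. Its sides stay at distance at least $R/3$ from the apexes. At each corner, join corresponding vertices of the two sides by paths of length at most $4\delta$, as in the second fact above. This divides the triangle into loops of length at most $12\delta+3$ that avoid the apexes. Each of these lifts to a loop, so the triangle lifts to a closed triangle.

Fix $a_0\in Z$ and a lift $\tilde a_0$. For $a\in Z$, lift a geodesic from $a_0$ to $a$, starting at $\tilde a_0$, and let $\tilde a$ be its endpoint. Since triangles lift, $\tilde a$ does not depend on the geodesic, and $d(\tilde a,\tilde b)\le d(a,b)$. Equality holds because $p$ is $1$-Lipschitz.

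In any distance-preserving lift, geodesics between the lifted points project to geodesics. So every such lift arises in this way from the lift of $a_0$. ∎

Let $\sigma\subset\bar S$ be $R$-clear, with at least two points. We define the *proxies* of a point $x\in\sigma$. If $x$ is not an apex, its only proxy is $x$. If $x$ is an apex, its proxies are the vertices $a$ with
$$d(a,x)=R\qquad\text{and}\qquad(a|y)_x\ge R/2\ \text{ for some }y\in\sigma\smallsetminus\{x\}.$$
Proxies exist, for example on geodesics from $x$ to the other points of $\sigma$. Let $\sigma^\circ$ be the set of all proxies of points of $\sigma$.

Let $v$ be an apex and let $a$ be a proxy of $x$. Then $(a|u)_v\ge R/2$ for some $u\in\sigma\smallsetminus\{v\}$. If $x=v$, this is the definition. Otherwise take $u=x$ and use (7). Since $\sigma$ is $R$-clear, hyperbolicity now gives
$$(a|b)_v\ge R/2-2\delta\ge R/3\qquad\text{for all }a,b\in\sigma^\circ.$$

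Lift $\sigma^\circ$ by Lemma 3.2. This lifts the points of $\sigma$ that are not apexes. Lift an apex $x\in\sigma$ to a preimage within distance $R$ of the lift of one of its proxies. Any two candidates are apexes at distance at most $4R$, so they coincide by (7).

We call the resulting lifts of $\sigma$ *canonical*. They form a single $N$-orbit, and the construction is $G$-equivariant. If $\tau$ is a face of $\sigma$ with at least two points, then $\tau^\circ\subset\sigma^\circ$. So canonical lifts of $\sigma$ restrict to canonical lifts of $\tau$.

**Lemma 3.3.** *The map $p$ is injective on $F$. If $W\subset F$ has at least two points, then $p(W)$ is $3R$-clear, and $W$ is a canonical lift of it.*

*Proof.* For $x,y\in F$ we have $d(px,py)\le e(x)+e(y)+2\ell$. With (7), this gives $(px|py)_v\ge10R-\ell\ge3R$ for every apex $v\ne px,py$. So $p(F)$ is $3R$-clear.

For $x\in F\cap G$ put $a_x=x$. For $x\in F\cap A$, let $a_x$ be the vertex of depth $9R$ on the vertical path from $x'$ to $x$. Any two of these vertices are joined in $X\smallsetminus A$ by a path of length at most $19R$. Lifting a geodesic and applying (I), we obtain:
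$$\text{if a geodesic from $pa_x$ to $pa_y$ avoids the apexes, then }d(a_x,a_y)=d(pa_x,pa_y).\tag{8}$$

Suppose $px=py$. If $x,y\in G$, then $x=y$ by (8). Otherwise both are apexes, and $(px'|py')_{px}\ge10R-\ell$. The vertices $pa_x,pa_y$ lie at distance $R$ from $px$ on geodesics to $px',py'$, so they are at most $4\delta$ apart. A geodesic between them avoids the apexes. By (8), $d(x,y)\le2R+4\delta$, and so $x=y$ by (7).

Finally, let $x\in W$ be an apex and let $y\in W\smallsetminus\{x\}$. Then $d(pa_x,px)=R$ and $d(pa_x,py)\le9R+2\ell+e(y)$. By (7),
$$(pa_x|py)_{px}\ge R-\ell\ge R/2.$$
So $pa_x$ is a proxy of $px$. By (8), the family $(a_x)_{x\in W}$ is a distance-preserving lift of a subset of $p(W)^\circ$. By the uniqueness in Lemma 3.2, it extends to such a lift of all of $p(W)^\circ$. The associated canonical lift of $p(W)$ is $W$. ∎

*Proof of Theorem 3.1.* For an $R$-clear $k$-simplex $\sigma$ in $\bar S$, let $c^\flat(\sigma)$ be the value of $c$ on a canonical lift. This is well defined because $N$ acts trivially on $V$. The map $c^\flat$ is equivariant and bounded by $\|c\|$. It vanishes on the boundary of every $R$-clear $(k+1)$-simplex, since canonical lifts are compatible with faces.

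Let $\Psi$ be given by Proposition 2.1 for $\bar S\subset Y$, in degrees up to $n+1$. Then $\bar c=c^\flat\circ\Psi$ is a cocycle of norm at most $(1+\varepsilon)\|c\|$. It agrees with $c$ on $F$ by Lemma 3.3. ∎

### Amenable peripheral subgroups

Let $F\subset G$ be finite. Call an epimorphism $\pi\colon G\to Q$ *$(F,n,\varepsilon)$-transporting* if it is injective on $F$ and has the following property. For every $2\le k\le n$, every Hilbert $Q$-module $V$, and every $V$-valued $k$-cocycle $c$ on $G$, there is a $V$-valued $k$-cocycle $\bar c$ on $Q$ with
$$\|\bar c\|\le(1+\varepsilon)\|c\|\qquad\text{and}\qquad\pi^*\bar c=c\ \text{ on }F^{k+1}.$$

**Corollary 3.4.** *If the $P_i$ are amenable, then all sufficiently long fillings are $(F,n,\varepsilon)$-transporting.*

*Proof.* A Hilbert-valued cocycle $c$ on $G$ extends to $S$ with the same norm. Indeed, let $\mu_s$ be the Dirac mass at $s$ for $s\in G$. For $s=gP_i$, let $\mu_s$ be the translate by $g$ of a left-invariant mean on $P_i$. The iterated mean
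$$(s_0,\dots,s_k)\longmapsto\int\!\cdots\!\int c(g_0,\dots,g_k)\,d\mu_{s_k}(g_k)\cdots d\mu_{s_0}(g_0)$$
is equivariant and satisfies the cocycle identity. Its alternation is the required extension. Apply Theorem 3.1 and restrict to $\bar G$. ∎

## 4. The Gromov norm and simplicial volume

Let $\alpha\in H_k(G;\mathbb R)$, with $2\leq k\leq n$, be represented by a chain with vertices in $F$. By Hahn–Banach there is a real cocycle $c$ with $\|c\|\le1$ and $\langle c,\alpha\rangle=\|\alpha\|$. If $\pi$ is $(F,n,\varepsilon)$-transporting, then $\langle\bar c,\pi_*\alpha\rangle=\|\alpha\|$. Hence
$$\|\pi_*\alpha\|\ge\frac{\|\alpha\|}{1+\varepsilon}.\tag{9}$$
Homomorphisms do not increase the seminorm, so **Theorem B** follows from Corollary 3.4.

*Proof of Theorem C(1).* The group $G=\pi_1M$ is hyperbolic relative to its cusp subgroups $P_i\cong\mathbb Z^{n-1}$. Choose an equivariant map of sets $f\colon\widetilde M\to S$ that sends the interior into $G$ and each boundary component to the corresponding coset. A real $n$-cocycle $c$ on $S$ gives a bounded singular cocycle $f^*c$ on $M$, by evaluation on the vertices of lifted simplices. Since $c$ is alternating, $f^*c$ vanishes on simplices in $\partial M$.

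Fix a relative fundamental cycle $z$ and $\varepsilon>0$. We claim that $c$ can be chosen with
$$\|c\|\le1+\varepsilon,\qquad f^*c(z)=\|M,\partial M\|.$$

By Hahn–Banach there is a bounded relative cocycle $\beta$ with $\|\beta\|\le1$ and $\beta(z)=\|M,\partial M\|$. Any equivariant map $f_0\colon\widetilde M\to G$ induces the isometric isomorphism $H^n_b(G;\mathbb R)\cong H^n_b(M;\mathbb R)$. So the absolute class of $\beta$ is represented by $f_0^*c$ for a cocycle $c$ on $G$ of norm at most $1+\varepsilon$.

Extend $c$ to $S$ as in Corollary 3.4. The prism homotopy between $f$ and $f_0$ shows that $f^*c$ and $\beta$ have the same class in $H^n_b(M)$. Since $H_b^{n-1}(\partial M)=0$, they have the same class in $H^n_b(M,\partial M)$. This proves the claim.

Choose lifts of the simplices of $z$, and let $F$ be the image under $f$ of their vertices. The group $\pi_1M_T$ is the filling with $N_i=\pi_1T_i$. If the injectivity radii of the $T_i$ are large, Theorem 3.1 applies and gives a cocycle $\bar c$.

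Call the images of the boundary tori in $M_T$ the *cores*. The universal cover of $M_T$ is obtained from $\widetilde M/N$ by collapsing tori in its boundary. So $f$ induces an equivariant map $\bar f$ from this cover to $\bar S$, which is constant on each lifted core.

The cocycle $\bar f^*\bar c$ on $M_T$ vanishes on simplices in the cores. Its value on the image of $z$ is $\|M,\partial M\|$. That image represents the fundamental class of $M_T$ relative to the cores. Therefore
$$\|M,\partial M\|=\langle\bar f^*\bar c,[M_T]\rangle\le(1+\varepsilon)^2\|M_T\|.$$
Together with the upper bound of Fujiwara and Manning, this proves the assertion. ∎

*Proof of Theorem C(2).* We use the following facts about a $2\pi$-filling, from [FM1] (see also [FM2, §2.1]). It is aspherical. The core groups $P_i/\pi_1T_i$ embed in its fundamental group, and this group is hyperbolic relative to the core groups of rank at least two.

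Suppose that $\pi_1M_{T^j}\to\pi_1M_T$ as marked groups. Intersecting the kernels with $P_i$, we see that each element of $P_i$ lies in $\pi_1T_i^j$ for all large $j$ if it lies in $\pi_1T_i$, and for no large $j$ otherwise.

Since $\pi_1T_i$ is finitely generated, it is contained in $\pi_1T_i^j$ for large $j$. The subgroups
$$\pi_1T_i^j/\pi_1T_i\ \le\ P_i/\pi_1T_i$$
eventually miss any given finite set of non-trivial elements. They are direct summands, so they are eventually trivial when the core group has rank at most one.

Thus either $M_{T^j}=M_T$ eventually, or the groups $\pi_1M_{T^j}$ are longer and longer fillings of the relatively hyperbolic group $\pi_1M_T$. The collapse $M_T\to M_{T^j}$ induces the filling map and preserves the fundamental class. By Theorem B, $\|M_{T^j}\|\to\|M_T\|$. ∎

## 5. Simple torsion quotients

### Non-triviality survives transport

**Lemma 5.1.** *Let $c$ be a Hilbert-valued $2$-cocycle on a group, with trivial bounded cohomology class. Then $c=db$ for an equivariant cochain $b$ with $\|b\|\le5\|c\|$.*

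*Proof.* We may assume $D=\|c\|>0$. Write $c=db$ with $b$ bounded and equivariant. The affine isometries $\alpha_g\xi=g\xi+b(1,g)$ satisfy $\|\alpha_g\alpha_h\xi-\alpha_{gh}\xi\|\le D$.

Put $\rho(\xi)=\sup_g\|\alpha_g\xi-\xi\|$. This is the norm of the primitive $(x,y)\mapsto b(x,y)+y\xi-x\xi$ of $c$. So it suffices to show that $\rho_0=\inf\rho$ is less than $5D$.

Given $\xi$, let $\zeta$ be the circumcentre of $\{\alpha_h\xi\}_h$, and let $r\le\rho(\xi)$ be its circumradius. For every $g$, this set also lies in the ball of radius $r+D$ about $\alpha_g\zeta$. The parallelogram law at the midpoint of $\zeta$ and $\alpha_g\zeta$ gives
$$r^2\le\tfrac12r^2+\tfrac12(r+D)^2-\tfrac14\|\zeta-\alpha_g\zeta\|^2 .$$
So $\rho(\zeta)^2\le4\rho(\xi)D+2D^2$. Hence $\rho_0^2\le4\rho_0D+2D^2$, and $\rho_0\le(2+\sqrt6)D<5D$. ∎

**Lemma 5.2.** *Let $G$ be a non-elementary hyperbolic group. There is a finite set $F_0\subset G$ such that every $(F_0,2,1)$-transporting quotient of $G$ lies in $\mathcal C_{\rm reg}$.*

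*Proof.* We have $H^2_b(G,\ell^1G)\ne0$ by [HO]; see also [MMS]. The map $H_b^2(G,\ell^1G)\to H^2_b(G,\ell^2G)$ is injective. Indeed, by [BM] there is a measure $G$-space $B$ such that, for separable dual modules $V$, the space $H^2_b(G,V)$ is naturally the space of bounded measurable alternating equivariant cocycles $B^3\to V$.

Fix an $\ell^1G$-valued $2$-cocycle $c$ of norm $1$ whose class in $H^2_b(G,\ell^2G)$ is non-zero. Let $F_1\subset F_2\subset\cdots$ be finite sets exhausting $G$. If the lemma fails, there are $(F_j,2,1)$-transporting quotients $\pi_j\colon G\to Q_j$ with $Q_j\notin\mathcal C_{\rm reg}$.

Summation over the fibres of $\pi_j$ is an equivariant map $\ell^1G\to\ell^2Q_j$ of norm at most $1$. Apply it to $c$ and transport the result to $Q_j$. We obtain a cocycle $c_j$ on $Q_j$ with $\|c_j\|\le2$. By Lemma 5.1, $c_j=db_j$ with $\|b_j\|\le10$.

Along a subsequence, the limit
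$$b(x,y)(g)=\lim_jb_j(\pi_jx,\pi_jy)(\pi_jg)$$
exists for all $x,y,g\in G$. The cochain $b$ is equivariant. Every finite subset of $G$ eventually injects into $Q_j$, so $\|b(x,y)\|_2\le10$. Finally,
$$db(x,y,z)(g)=\lim_j\sum_{h\in g\ker\pi_j}c(x,y,z)(h)=c(x,y,z)(g),$$
because $c(x,y,z)$ is summable and $g\ker\pi_j$ meets $F_j$ only in $g$ for large $j$. This contradicts the choice of $c$. ∎

### The inductive step

Call a hyperbolic group *admissible* if it is non-elementary and has no non-trivial finite normal subgroup. An element $u$ of infinite order lies in a unique maximal virtually cyclic subgroup $E(u)$, the stabiliser of its pair of fixed points $u^\pm\in\partial G$. Two such elements are *commensurable* if they have conjugate non-zero powers. We use two standard facts.

* **(H1)** If $u_1,\dots,u_r$ are pairwise non-commensurable, then $G$ is hyperbolic relative to $E(u_1),\dots,E(u_r)$ [Bo, Theorem 7.11].
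* **(H2)** An admissible group contains arbitrarily many pairwise non-commensurable elements $h$ of infinite order with $E(h)=\langle h\rangle$ [Ol, §3], [Hu, §5].

**Lemma 5.3.** *Let $G$ be admissible, let $u\in G$ have infinite order, and fix $F,n,\varepsilon$. For all sufficiently large $q$ with $\langle u^q\rangle\lhd E(u)$, the quotient $G/\langle\!\langle u^q\rangle\!\rangle$ is admissible and $(F,n,\varepsilon)$-transporting.*

The normality condition holds for all multiples of some positive integer.

*Proof.* Choose $h_1,h_2$ as in (H2), neither commensurable with $u$. Fill $E(u),\langle h_1\rangle,\langle h_2\rangle$ with kernels $\langle u^q\rangle,1,1$. For large $q$, this filling is transporting by Corollary 3.4.

By (F1), the quotient is hyperbolic relative to a finite group and the two infinite cyclic groups $\langle h_i\rangle$. So it is hyperbolic. Peripheral subgroups form an almost malnormal family. Hence $\langle h_1\rangle\cap\langle h_2\rangle=1$, and the quotient is non-elementary. A finite normal subgroup centralises a non-zero power of $h_1$, so it lies in $\langle h_1\rangle$ and is trivial. ∎

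**Lemma 5.4.** *Let $G$ be admissible, let $1\ne K\lhd G$, and let $s\in G$. The coset $sK$ contains an element $u$ of infinite order such that $\langle u^q\rangle\lhd E(u)$ for all $q$.*

*Proof.* Let $\Omega$ be the set of ordered pairs of distinct points of $\partial G$ that are not both fixed by a non-trivial element of finite order. It is non-empty by (H2).

The set $\Omega$ is open. Indeed, an element of finite order that fixes both ends of a geodesic moves the points of that geodesic a uniformly bounded distance. Geodesics whose ends are near a given pair all meet a fixed ball. So near that pair only finitely many elements need be considered, and each has a closed fixed set.

The subgroup $K$ is infinite and normal, so its limit set is $\partial G$. Hence the pairs $(h^-,h^+)$, for $h\in K$ of infinite order, are dense in $\partial G\times\partial G$. Choose such an $h$ with $(h^-,sh^+)\in\Omega$.

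By north–south dynamics, $u=sh^j$ has infinite order for large $j$, and $(u^-,u^+)$ tends to $(h^-,sh^+)$. So $(u^-,u^+)\in\Omega$ for large $j$. The maximal finite normal subgroup of $E(u)$ fixes $u^-$ and $u^+$, so it is trivial. Thus $E(u)$ is infinite cyclic or infinite dihedral, and all its infinite cyclic subgroups are normal. ∎

### Proof of Theorem A

The total real homology of a hyperbolic group is finite-dimensional. Choose $n\ge2$ with $H_k(G;\mathbb R)=0$ for $k>n$, and put $\eta=\min\{1,\varepsilon/2\}$.

In each degree $2\le k\le n$, choose a finite $\eta$-net, for the seminorm, in the set of classes of seminorm $1$. Let $F\subset G$ be a finite set containing the vertices of chains representing these classes, as well as the set $F_0$ of Lemma 5.2.

It suffices to construct an $(F,n,\eta)$-transporting quotient $Q$ that is infinite, simple and torsion. Assertion (1) then follows from Lemma 5.2. By (9), every class $\alpha$ of seminorm $1$ satisfies
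$$\|\pi_*\alpha\|\ge(1+\eta)^{-1}-\eta\ge1-\varepsilon,$$
which gives assertion (2).

Enumerate $G=\{x_1,x_2,\dots\}$, and choose $\eta_j>0$ with $\prod_j(1+\eta_j)\le1+\eta$. We construct admissible groups $G=G_0\to G_1\to\cdots$ and finite sets $F\subset F_1\subset F_2\subset\cdots\subset G$.

Before step $j$, choose $F_j$ to contain $1,x_1,\dots,x_j$ and to have at least $j$ distinct images in $G_{j-1}$. We require $G_{j-1}\to G_j$ to be transporting for the image of $F_j$, with parameters $n$ and $\eta_j$.

The steps are grouped into rounds. Round $i$ is as follows.

1. If $x_i$ has infinite order in the current group, kill a large power of it by Lemma 5.3. Otherwise take the identity map as a step.
2. If $x_i$ is now non-trivial, do the following for each $s$ in a fixed finite generating set of $G$. Let $K$ denote the normal closure of $x_i$ in the current group. By Lemmas 5.4 and 5.3, impose a relation $u^q=1$, where $u\in sK$ and $q$ is a large prime. Then repeat this once, in the new group, with a different large prime $q'$.

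During part 2 the element $x_i$ stays non-trivial, since $1,x_i\in F_j$. After the two steps for $s$, both $s^q$ and $s^{q'}$ lie in $K$, so $s\in K$. At the end of round $i$, therefore, $x_i$ has finite order, and it is either trivial or normally generates the current group.

Let $Q$ be the direct limit. It is infinite, since the image of $F_j$ in $G_{j-1}$ injects into all later groups. It is torsion and simple by construction.

It remains to check that $G\to Q$ is $(F,n,\eta)$-transporting. It is injective on $F$. Let $V$ be a Hilbert $Q$-module, and let $c_0$ be a $V$-valued $k$-cocycle on $G$, with $2\le k\le n$. Successive transport gives cocycles $c_j$ on $G_j$ with $\|c_j\|\le(1+\eta)\|c_0\|$.

The pullbacks of $c_{j-1}$ and $c_j$ to $G$ agree on $F_j^{k+1}$. So these pullbacks are eventually constant on each tuple. Their limit is a cocycle of norm at most $(1+\eta)\|c_0\|$ that agrees with $c_0$ on $F^{k+1}$. Two tuples with the same image in $Q$ have the same image in $G_j$ for large $j$. Hence the limit descends to the required cocycle on $Q$. ∎
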